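\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\hh}{\widehat{h}}

\begin{document}

\title[Non-density of geometric local systems]
{Normalized heights and the non-density of local systems of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
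Let $X$ be a hyperbolic complex algebraic curve other than $\mathbb{P}^1\setminus\{0,1,\infty\}$. We prove that in every rank $r\geq 2$ the local systems of geometric origin on $X$ are not Zariski dense in the character variety. Thus the density conjecture of Esnault--Kerz and Budur--Wang, which Landesman and Litt disproved for very general curves in small rank, fails for each of these curves, including those defined over number fields. We also prove a Manin--Mumford type theorem for families of local systems on varieties of any dimension. The proofs use Breuillard's height gap theorem and the method by which it was established.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A local system of rank one on a smooth complex variety is of geometric origin exactly when it has finite order. In rank one, therefore, the local systems of geometric origin are Zariski dense among all local systems. Esnault and Kerz \cite{EK} and Budur and Wang \cite{BW} conjectured that this density persists in every rank. Landesman and Litt \cite{LL} found counterexamples, namely very general curves whose genus is large compared to the rank. This left open what happens on a prescribed curve, such as a curve over a number field, and what happens in large rank. In this paper we settle the question in all ranks for all curves but one. Our tool is the normalized height of a finite set of matrices, introduced by Breuillard in \cite{Br}.

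\bigskip
\textit{Definitions.}

Let $X$ be a smooth connected quasi-projective variety over $\C$ with fundamental group $\pi$. The \textbf{character variety}
\[
M(X,r)=\Hom(\pi,GL_r)/\!/GL_r
\]
is an affine variety over $\Q$. Its complex points are the isomorphism classes of semisimple local systems of rank $r$ on $X$. A local system is \textbf{of geometric origin} if its restriction to some dense Zariski open set $U\subset X$ is a direct summand of $R^if_*\C$ for a smooth projective morphism $f:Y\to U$. A curve has \textbf{type} $(g,n)$ if it is the complement of $n$ points in a smooth projective curve of genus $g$. It is \textbf{hyperbolic} if $2g-2+n>0$.

\bigskip
\textit{Non-density and a Manin--Mumford theorem.}

Our main result is the following.

\begin{theorem}\label{main0}
Let $X$ be a hyperbolic curve of type $(g,n)\neq(0,3)$ and let $r\geq 2$. Then the local systems of geometric origin are not Zariski dense in $M(X,r)$.
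\end{theorem}

On a curve which is not hyperbolic, $\pi$ is abelian and density holds. It also holds for $(g,n)=(0,3)$ and $r=2$, where the irreducible local systems with quasi-unipotent local monodromy are hypergeometric, and so of geometric origin \cite{Ka}. The one remaining case is $(g,n)=(0,3)$ with $r\geq 3$. We do not decide it.

The second result concerns subvarieties of $M(X,r)$, for $X$ of any dimension.

\begin{theorem}\label{mm0}
Let $X$ be a smooth projective variety and let $Z\subset M(X,r)_\C$ be an irreducible closed subvariety containing a local system with finite monodromy. If the local systems of geometric origin are Zariski dense in $Z$, then every local system in $Z$ has virtually abelian monodromy.
\end{theorem}

For example, consider an irreducible one-parameter algebraic family of local systems on a projective variety. If it passes through the trivial local system and is not virtually abelian, then only finitely many of its members come from geometry. Section \ref{state} contains stronger forms of both theorems.

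\bigskip
\textit{Earlier work.}

Deligne \cite{De} showed that, for fixed $X$ and $r$, only finitely many local systems of geometric origin have their traces in a given number field. The difficulty is thus that the trace fields may have unbounded degree.

The closest earlier result is that of Landesman and Litt \cite{LL}. They prove that on an analytically very general hyperbolic curve of genus $g$, every local system of geometric origin of rank $r<2\sqrt{g+1}$ has finite monodromy, and they deduce non-density for $1<r<2\sqrt{g+1}$. In that range their conclusion is stronger than ours. Their method deforms the curve, so it does not apply to a prescribed one. Apart from small cases in which the non-unitary variations of Hodge structure are rigid, we know of no earlier non-density theorem for a prescribed curve. In the opposite direction, Lam and Litt \cite{LaL} constructed a Zariski dense set of local systems of geometric origin in one particular surface inside $M(X,2)$, for every $X$ of type $(0,4)$.

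We borrow several ideas. The role of unstable vector bundles comes from \cite{LL}. Deroin and Tholozan \cite{DT} and Tholozan and Toulisse \cite{TT} found compact components of real character varieties in genus zero which consist of non-unitary variations of Hodge structure, and showed that simple loops are elliptic there. Proposition \ref{simple} is modelled on this phenomenon and uses Goldman's twist deformations \cite{Go}. The height gap theorem was applied to groups that are compact at most archimedean places by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. Proposition \ref{nomass} is proved with an auxiliary polynomial, in the tradition of Fekete \cite{Fe} and Bombieri--Pila \cite{BP}.

\bigskip
\textit{Outline of the proofs.}

A local system of geometric origin is integral, so its normalized height is an average over its complex Galois conjugates. All these conjugates underlie variations of Hodge structure, and such local systems form a compact set $\V\subset M(X,r)(\C)$.

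Suppose that a Zariski dense sequence of such points exists in a subvariety. We show, using the product formula, that their Galois orbits cannot accumulate mass on any analytic set of lower dimension, whether algebraic or not.

In the setting of Theorem \ref{mm0}, the non-unitary part of $\V$ lies in such a set. Hence the normalized height tends to zero along the sequence, and this contradicts the height gap theorem.

In the setting of Theorem \ref{main0}, the non-unitary part of $\V$ can be large, and the height gap theorem does not apply directly. We follow its proof instead. A local study of period maps shows that, outside countably many analytic sets of lower dimension, the eigenvalues of each simple loop have modulus one on $\V$. So these eigenvalues have small height. As in \cite[\S 7.1]{Br}, Zhang's theorem on small points of tori then forces a multiplicative relation between them, and we check that no such relation exists.

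\bigskip
\textit{Outline of the paper.}

Section \ref{basic} introduces special points and computes their heights. Section \ref{state} states the results in full, and Section \ref{reduc} makes some reductions. Section \ref{local} contains the analysis at a single archimedean place. In Section \ref{global} we average over all places. Section \ref{proofs} completes the proofs.

\section{Special points and their heights}\label{basic}

\subsection{The normalized height}

Write $\Rep=\Hom(\pi,GL_r)$ and $M=M(X,r)$, both with their reduced structure, and let $q:\Rep\to M$ be the quotient map. The trace functions $t_\gamma$, $\gamma\in\pi$, generate the coordinate ring of $M$. We use finitely many of them to embed $M$ in an affine space over $\Q$. For $x\in M(\C)$ let $\Lambda_\gamma(x)$ be the largest modulus of an eigenvalue of $\gamma$ at $x$. This is a continuous function of $x$. For $x\in M(\Qb)$ let $\mu_x$ be the uniform probability measure on the Galois orbit of $x$ in $M(\C)$.

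Let $F\subset GL_r(K)$ be finite, with $K$ a number field, and let $v$ be a place of $K$. The joint spectral radius of $F$ at $v$ satisfies
\begin{equation}\label{jsr}
R_v(F)=\inf_{k\geq1}\|F^k\|_v^{1/k}=\sup_{k\geq1}\Lambda_v(F^k)^{1/k},
\end{equation}
where $\|F^k\|_v$ is the largest operator norm of a product of $k$ elements of $F$, and $\Lambda_v(F^k)$ is the largest absolute value of an eigenvalue of such a product \cite[\S2.1]{Br}. The same formula holds for finite sets of complex matrices. With $n_v$ the local degree, the normalized height of $F$ is
\[
\hh(F)=\frac1{[K:\Q]}\sum_v n_v\log^+R_v(F).
\]

\begin{theorem}[Height gap, {\cite[Theorem 3.1]{Br}}]\label{gap}
There is $\varepsilon(r)>0$ such that $\hh(F)\geq\varepsilon(r)$ for every finite $F\subset GL_r(\Qb)$ generating a group which is not virtually solvable.
\end{theorem}

Fix a finite generating set $S$ of $\pi$. By the second expression in \eqref{jsr}, the joint spectral radius of $\rho(S)$ depends only on $x=q(\rho)$. For $x\in M(\C)$ we denote it by $R(x)$. For $x=q(\rho)\in M(\Qb)$ we set $\hh(x)=\hh(\rho(S))$.

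\subsection{Period maps}

A \emph{Hodge type} is a sequence $(h^0,\dots,h^{r-1})$ of non-negative integers with sum $r$. Given one, let $Q$ be the hermitian form on $\C^r=\bigoplus\C^{h^p}$ which is $(-1)^p$ times the standard form on the $p$-th summand. Let $\Fl$ be the variety of decreasing filtrations $F^\bullet$ of $\C^r$ with $\dim F^p/F^{p+1}=h^p$. Let $D\subset\Fl$ be the orbit of the standard filtration under the unitary group $U(Q)$. This orbit is open and has compact stabilizers, and we give it an invariant Riemannian metric. A holomorphic map to $\Fl$ is \emph{horizontal} if the derivatives of local sections of $F^p$ lie in $F^{p-1}$.

Let $X=\HH/\pi$ be a hyperbolic curve, where $\HH$ is the upper half-plane. A local system underlies a polarized complex variation of Hodge structure, or a \emph{variation} for short, if its monodromy is conjugate to some $\rho:\pi\to U(Q)$ which admits a \emph{period map}. This means a $\rho$-equivariant horizontal holomorphic map $f:\HH\to D$. Our finitely many Hodge types suffice, because a variation with a gap in its Hodge numbers splits as a direct sum, and the summands can be shifted.

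By a theorem of Griffiths and Schmid (\cite{GS}, see also \cite[\S3]{Sc}), there is $C=C(r)$ such that
\begin{equation}\label{lip}
\text{every horizontal holomorphic map $\HH\to D$ is $C$-Lipschitz.}
\end{equation}
Let $\V\subset M(\C)$ be the set of classes of variations. The compactness in the next lemma goes back to Deligne \cite{De}.

\begin{lemma}\label{compact}
If $X$ is a hyperbolic curve, then $\V$ is compact and $R$ is upper semicontinuous on $\V$.
\end{lemma}

\begin{proof}
Fix $o\in\HH$. Let $\mathcal K\subset\Rep(\C)$ be the set of representations which, for some Hodge type, have a period map sending $o$ to the standard filtration. Then $q(\mathcal K)=\V$. By \eqref{lip}, each $\rho(\gamma)$ stays in a compact subset of $U(Q)$ as $\rho$ ranges over $\mathcal K$. By Arzel\`a--Ascoli the period maps form a normal family, and their limits are again period maps. So $\mathcal K$ is compact. The first expression in \eqref{jsr} shows that $R\circ q$ is upper semicontinuous. Hence each set $\V\cap\{R\geq a\}$ is the image of a compact set.
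\end{proof}

\subsection{Special points}

Let $X$ again be arbitrary. Call $x\in M(\Qb)$ \textbf{special} if all the $t_\gamma(x)$ are algebraic integers and every Galois conjugate of $x$ underlies a polarized complex variation of Hodge structure on $X$.

\begin{lemma}\label{geom}
Local systems of geometric origin are special.
\end{lemma}

\begin{proof}
This is well known. The local system $R^if_*\C$ on $U$ is semisimple and has an integral structure. So its irreducible constituents have algebraic integer traces and are permuted by the Galois group. Each constituent underlies a variation on $U$ \cite[1.13]{De}. If its monodromy factors through $\pi_1(X)$, a property which is Galois invariant, then the variation extends to $X$ by Griffiths' extension theorem \cite[\S9]{Gr}.
\end{proof}

\begin{lemma}\label{heights}
Let $x$ be special and let $\lambda$ be an eigenvalue of $\gamma\in\pi$ at $x$. Write $h$ for the Weil height. Then
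\[
\hh(x)=\int\log^+R\,d\mu_x\qquad\text{and}\qquad h(\lambda)\leq\int\log^+\Lambda_\gamma\,d\mu_x .
\]
\end{lemma}

\begin{proof}
The traces of all powers of any element of $\pi$ are integral at $x$, so its eigenvalues are algebraic integers. Hence the finite places contribute nothing to $h(\lambda)$. By \eqref{jsr} they contribute nothing to $\hh(x)$ either. The archimedean contribution is an average over the complex embeddings of a field of definition, and these cover the Galois orbit of $x$ uniformly.
\end{proof}

\section{Statement of the results}\label{state}

By Lemma \ref{geom}, the next two theorems imply Theorems \ref{main0} and \ref{mm0}.

\begin{theorem}[Non-density]\label{main}
Let $X$ be a hyperbolic curve of type $(g,n)\neq(0,3)$ and let $r\geq2$. Then the special points are not Zariski dense in $M(X,r)$.
\end{theorem}

For $X$ of any dimension, fix a smooth projective compactification whose boundary is a normal crossings divisor. By the local monodromies we mean the images of small loops around the components of this divisor.

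\begin{theorem}[Manin--Mumford]\label{mm}
Let $X$ be a smooth quasi-projective variety and let $Z\subset M(X,r)_\C$ be an irreducible closed subvariety. Assume that

$(a)$ the eigenvalues of the local monodromies are constant on $Z$,

$(b)$ some point of $Z$ has finite monodromy.

\noindent If the special points are Zariski dense in $Z$, then every point of $Z$ has virtually abelian monodromy.
\end{theorem}

Condition $(a)$ is empty when $X$ is projective. The hypergeometric family shows that $(a)$ cannot be dropped, and the examples of \cite{LaL} show that $(b)$ cannot be dropped. We record two consequences.

\begin{corollary}\label{curves}
Let $Z$ be an irreducible curve in $M(X,r)_\C$ satisfying $(a)$ and $(b)$, and suppose that some point of $Z$ has monodromy which is not virtually abelian. Then $Z$ contains only finitely many local systems of geometric origin.
\end{corollary}

\begin{corollary}\label{groups}
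Let $X$ be a projective curve of genus at least $2$ and let $G\subset GL_r(\C)$ be a connected non-abelian reductive group. Then the representations $\pi\to G$ of geometric origin are not Zariski dense in $\Hom(\pi,G)$.
\end{corollary}

\section{Preliminary reductions}\label{reduc}

\subsection{Virtually abelian monodromy}

\begin{lemma}\label{vab}
A point of $M(\C)$ has virtually solvable monodromy if and only if it has virtually abelian monodromy. These points form a closed subvariety $M^{ab}$ defined over $\Q$.
\end{lemma}

\begin{proof}
There is $J=J(r)$ such that every virtually solvable subgroup of $GL_r(\C)$ has a triangularizable subgroup of index at most $J$ \cite[3.6 and 10.10]{We}. Let $\pi_0$ be the intersection of the subgroups of $\pi$ of index at most $J$. It is normal and of finite index. If $\rho(\pi)$ is virtually solvable, then $t_\gamma(\rho)=r$ for all $\gamma\in[\pi_0,\pi_0]$. Conversely, suppose that these equations hold and $\rho$ is semisimple. The restriction of $\rho$ to the normal subgroup $[\pi_0,\pi_0]$ is then semisimple with trivial character, so $\rho(\pi_0)$ is abelian.
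\end{proof}

\subsection{Reduction to a curve}

\begin{proposition}\label{tocurve}
In proving Theorem \ref{mm} we may assume that $X$ is a hyperbolic curve, that $Z$ contains the trivial local system, and that the local monodromies are unipotent at every point of $Z$.
\end{proposition}

\begin{proof}
A general complete intersection curve in the compactification of $X$ is smooth and meets the boundary transversally at smooth points. Let $Y$ be its intersection with $X$. Then $\pi_1(Y)\to\pi$ is surjective, by the Lefschetz theorem \cite[Part II, \S5.1]{GM}. Let $Y'\to Y$ be the finite \'etale cover which trivializes the local system in $(b)$.

Pullback is a morphism $M(X,r)\to M(Y',r)$ which preserves special points. A point has virtually abelian monodromy if and only if its image does. So we may replace $X$ by $Y'$ and $Z$ by the closure of its image. The eigenvalues of the new local monodromies are constant by $(a)$, and they equal $1$ at the trivial local system. If $Y'$ is not hyperbolic, its fundamental group is abelian and there is nothing to prove.
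\end{proof}

\subsection{Fuchsian points}\label{fuchs}

From now on $X=\HH/\pi$ is a hyperbolic curve of type $(g,n)$, with compactification $\overline X$ and punctures $p_1,\dots,p_n$. We write $c_i\in\pi$ for a loop around $p_i$.

The variety $M$ is geometrically irreducible. This is clear for $n>0$, when $\pi$ is free, and it is \cite[Theorem 11.1]{Si2} for $n=0$. The irreducible local systems are smooth points of $M$, and over them $q$ is a principal $PGL_r$-bundle.

Consider the hyperbolic structures with geodesic boundary on the compact surface whose interior is homeomorphic to $X$. Their holonomies lift to $SL_2(\mathbb R)$. Let $\mathcal T$ be a connected component of the set of lifted holonomies. Since Teichm\"uller space is connected, every marked hyperbolic structure occurs in $\mathcal T$. For $\phi\in\mathcal T$, let $\ell_\phi(\gamma)$ be the length of the closed geodesic in the class $\gamma$, and put $\rho_\phi=\mathrm{Sym}^{r-1}\phi$.

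\begin{lemma}\label{sym}
The restriction of $\rho_\phi$ to any non-abelian subgroup of $\pi$ is irreducible. For $\gamma\neq1$, the eigenvalues of $\rho_\phi(\gamma)$ have distinct moduli, of which the largest is $\exp((r-1)\ell_\phi(\gamma)/2)$.
\end{lemma}

\begin{proof}
The image under $\phi$ of a non-abelian subgroup is Zariski dense in $SL_2$, and $\phi(\gamma)$ is hyperbolic for $\gamma\neq1$.
\end{proof}

\section{Local estimates on variations of Hodge structure}\label{local}

In this section we work over $\C$. The two results needed later are Propositions \ref{unstable} and \ref{simple}.

\subsection{Negligible sets}

Let $W$ be a closed subvariety of $M$ of pure dimension $d\geq1$. Call a subset of $W(\C)$ \textbf{negligible} in $W$ if it is covered by countably many holomorphic images of polydiscs of dimension $d-1$. Analytic subsets of dimension less than $d$ are negligible, since they are countable unions of manifolds.

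\begin{lemma}\label{sard}
Let $U$ be an open subset of the smooth locus of $W(\C)$. Let $p:\F\to U$ be a holomorphic map, where $\F$ is a second countable complex space. Then there is a negligible set $E\subset U$ such that a local holomorphic section of $p$ passes through every point of $p^{-1}(U\setminus E)$.
\end{lemma}

\begin{proof}
From each irreducible component of $\F$ remove the singular points, and then the points where the rank of $p$ drops. By induction on the dimension, $\F$ is a countable union of locally closed submanifolds on each of which $p$ has constant rank. Let $E$ be the union of the images of those of rank less than $d$. It is negligible by the constant rank theorem. On the other submanifolds $p$ is a submersion.
\end{proof}

\subsection{Unstable bundles}

\begin{proposition}\label{unstable}
Let $W\subset M$ be a closed subvariety of pure dimension $d\geq1$ on which the local monodromies are unipotent. Assume that each irreducible component of $W_\C$ contains the trivial local system. Then $\{x\in\V\cap W(\C):R(x)>1\}$ is negligible in $W$.
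\end{proposition}

\begin{proof}
Let $\Rep^u\subset\Rep$ be the closed subvariety on which all the $\rho(c_i)$ are unipotent. For $\rho\in\Rep^u(\C)$, let $E_\rho$ be Deligne's canonical extension to $\overline X$ of the associated flat bundle. It has degree zero. Since $\log\rho(c_i)$ is a polynomial in $\rho(c_i)$, the $E_\rho$ form a holomorphic family. Let $\mathcal U$ be the set of $\rho$ for which $E_\rho$ has a subbundle of positive degree. As in any holomorphic family of bundles on a compact curve, this is a closed analytic subset (cf. \cite[\S4]{NS}). It is invariant under conjugation.

The image of a closed invariant analytic subset under a reductive quotient of an affine variety is closed and analytic \cite{Sn}. So $q(\mathcal U)$ is a closed analytic subset of $M(\C)$. It does not contain the trivial local system. Otherwise $\mathcal U$, being closed and invariant, would contain the trivial representation, whose bundle is trivial. Hence $q(\mathcal U)$ meets each irreducible component of $W(\C)$ in an analytic subset of dimension less than $d$.

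Finally, let $\rho\in\Rep^u(\C)$ underlie a variation. The Hodge filtration extends to a filtration of $E_\rho$ by subbundles $\overline F{}^p$. By Griffiths' curvature formula, $\deg\overline F{}^p\geq0$, with equality only if $F^p$ is flat (see \cite{Si1} and \cite[\S4.1]{LL}). If every $F^p$ is flat, then $\rho$ preserves the Hodge metric and $R(q(\rho))=1$. Thus $R(q(\rho))>1$ implies $\rho\in\mathcal U$.
\end{proof}

\subsection{Period maps at a cusp}

We need an elementary case of the nilpotent orbit theorem, with uniform constants.

Fix a Hodge type. Let $T\in U(Q)$, and let $f:\HH\to D$ be horizontal and holomorphic with $f(\tau+1)=Tf(\tau)$. By \eqref{lip},
\begin{equation}\label{disp}
d(f(\tau),Tf(\tau))\leq C/\mathrm{Im}\,\tau .
\end{equation}
So some conjugates of $T$ accumulate on a compact subgroup of $U(Q)$. It follows that the eigenvalues of $T$ have modulus one, as in Borel's lemma \cite[4.5]{Sc}.

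Now let $L$ be a matrix with eigenvectors $e_1,\dots,e_r$ whose eigenvalues satisfy
\begin{equation}\label{order}
\mathrm{Re}\,\alpha_1<\dots<\mathrm{Re}\,\alpha_r<\mathrm{Re}\,\alpha_1+1,
\end{equation}
and let $T=\exp(2\pi iL)$. The fixed points of $T$ in $\Fl$ are the finitely many \emph{coordinate flags}. Such a flag $w$ assigns a degree $w(a)$ to each index $a$, and its $p$-th step is spanned by the $e_a$ with $w(a)\geq p$. It is the origin of an affine chart $O_w\subset\Fl$. This chart consists of the flags $(1+u)w$, where $u$ has entries $u_{ab}$ for $w(a)<w(b)$ and zeros elsewhere, in the basis $(e_a)$. Put
\[
S_w=\{u\in O_w:\ u_{ab}=0\text{ whenever }a<b\}.
\]
If $f$ satisfies $f(\tau+1)=Tf(\tau)$, then
\[
\Phi(z)=\exp(-2\pi i\tau L)f(\tau)
\]
is a function of $z=e^{2\pi i\tau}$. When the $\alpha_a$ are real, the coordinates $u_{ab}$ of $f(\tau)$ and $\Phi_{ab}$ of $\Phi(z)$ in $O_w$ are related by
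\begin{equation}\label{coords}
|u_{ab}|=|z|^{\alpha_a-\alpha_b}\,|\Phi_{ab}(z)|.
\end{equation}

\begin{lemma}\label{cusp}
Assume that $T\in U(Q)$ and that the $\alpha_a$ are real.

$(i)$ There is $\delta>0$ with the following property. For every horizontal holomorphic $f:\HH\to D$ with $f(\tau+1)=Tf(\tau)$, there is a coordinate flag $w\in D$ such that $\Phi$ extends holomorphically to $0$, maps $\{|z|\leq\delta\}$ into $O_w$, and has $\Phi(0)\in S_w$.

$(ii)$ Given a coordinate flag $w\in D$ and $\delta,A>0$, there is $\delta'>0$ with the following property. Let $\Phi:\{|z|\leq\delta\}\to O_w$ be holomorphic, with coordinates bounded by $A$ and $\Phi(0)\in S_w$. Then $f(\tau)=\exp(2\pi i\tau L)\Phi(z)$ lies in $D$ whenever $0<|z|\leq\delta'$.
\end{lemma}

\begin{proof}
$(i)$ The eigenvalues of $T$ are distinct and of modulus one. So the $e_a$ are $Q$-orthogonal, and we may assume $Q(e_a,e_a)=\pm1$.

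Suppose that $g$ ranges over a subset of $U(Q)$ on which $g^{-1}Tg$ is bounded. Then the spectral projectors of $g^{-1}Tg$ are bounded. These are the maps $\pm Q(\,\cdot\,,g^{-1}e_a)\,g^{-1}e_a$, so the vectors $g^{-1}e_a$ are bounded, and $g$ stays in a compact set. Hence the function $F\mapsto d(F,TF)$ is proper on $D$. Its zeros are the coordinate flags lying in $D$.

Choose disjoint neighbourhoods $N_w\subset O_w$ of these flags, on which all $|u_{ab}|\leq1$. By properness and \eqref{disp}, there is $\delta$, independent of $f$, such that $f(\tau)\in\bigcup N_w$ for $|z|\leq\delta$. By connectedness a single $w$ occurs. Then \eqref{coords} gives $|\Phi_{ab}(z)|\leq|z|^{\alpha_b-\alpha_a}$. The exponent exceeds $-1$, so the singularity at $0$ is removable. The exponent is positive if $a<b$, so $\Phi(0)\in S_w$.

$(ii)$ By \eqref{coords}, $|u_{ab}|\leq A|z|^{\alpha_a-\alpha_b}$ for $a>b$. By \eqref{coords} and the Schwarz lemma, $|u_{ab}|\leq A\delta^{-1}|z|^{1+\alpha_a-\alpha_b}$ for $a<b$. All these exponents are positive. So $f(\tau)\to w$ as $z\to0$, uniformly in $\Phi$, and $D$ is a neighbourhood of $w$.
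\end{proof}

\subsection{The space of horizontal sections}

Let $B$ be a polydisc or $\C^*$. A \emph{marked family} over $B$ is a holomorphic family of representations $\rho_b:\pi\to GL_r(\C)$, together with holomorphic matrices $L_i(b)$ which satisfy \eqref{order} and $\exp(2\pi iL_i(b))=\rho_b(c_i)$.

For each puncture choose a coordinate $\tau$ on $\HH$ in which $c_i$ acts by $\tau\mapsto\tau+1$. Then $z=e^{2\pi i\tau}$ is a coordinate on $\overline X$ near $p_i$. Given a Hodge type, we extend the bundle $(\HH\times B\times\Fl)/\pi$ over $X\times B$ to a bundle $\mathcal E$ over $\overline X\times B$, by using
\[
(\tau,b,F)\mapsto\big(z,\,b,\,\exp(-2\pi i\tau L_i(b))F\big)
\]
as a trivialization near $p_i$.

Choose coordinate flags $w_1,\dots,w_n$, each defined relative to the eigenlines of the corresponding $L_i(b)$. Consider the pairs $(b,\Phi)$ such that $\Phi$ is a holomorphic section of $\mathcal E$ over $\overline X\times\{b\}$, is horizontal over $X$, and satisfies $\Phi(p_i)\in S_{w_i}$ for all $i$.

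By Douady's theorem \cite[\S10.2]{Do}, the holomorphic maps $\overline X\to\mathcal E$ form a complex space on which evaluation is holomorphic. Its topology is that of uniform convergence, so it is second countable. Our pairs form a locally closed analytic subset of it. Let $\F(B)$ be the disjoint union of these subsets over all Hodge types and all $(w_i)$. It comes with a holomorphic map $\F(B)\to B$. The construction is compatible with pulling back the family and with conjugating it.

By Lemma \ref{cusp}$(i)$, every period map for $\rho_b$, or for a conjugate of $\rho_b$, defines a point of $\F(B)$ over $b$. Conversely, a point of $\F(B)$ over $b$ defines a $\rho_b$-equivariant horizontal map $\HH\to\Fl$, whose image need not lie in $D$.

\subsection{Simple loops}

\begin{proposition}\label{simple}
Let $\gamma\in\pi$ be represented by a simple closed curve which is neither contractible nor peripheral. Then the set of $x\in\V$ at which $\gamma$ has an eigenvalue of modulus different from $1$ is negligible in $M$.
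\end{proposition}

\begin{proof}
\textit{Step 1: the negligible set.} Cutting along $\gamma$ presents $\pi$ either as an amalgam $\pi'*_{\langle\gamma\rangle}\pi''$, or as an HNN extension of $\pi'\ni\gamma$ with a stable letter $\beta$ such that $\beta\gamma\beta^{-1}\in\pi'$. The groups $\pi'$ and $\pi''$ are finitely generated and non-abelian, and we choose each $c_i$ inside one of them. In the HNN case all mention of $\pi''$ should be ignored.

Let $M^0\subset M$ be the Zariski open set on which the restrictions to $\pi'$ and $\pi''$ are irreducible and each $c_i$ has distinct eigenvalues. It is non-empty by Lemma \ref{sym}, so its complement is negligible.

At a point of $\V\cap M^0$ the eigenvalues of the $c_i$ are distinct and of modulus one. So the point has a polydisc neighbourhood $U\subset M^0(\C)$ carrying a marked family given by a section of $q$. Cover $\V\cap M^0$ by countably many such $U$, and apply Lemma \ref{sard} to each map $\F(U)\to U$. Let $E$ be the union of $M\setminus M^0$ and the resulting negligible sets.

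Let $x\in\V\setminus E$, represented by $\rho:\pi\to U(Q)$ with a period map. We assume that $\rho(\gamma)$ has an eigenvalue off the unit circle and derive a contradiction. The Hodge type is fixed from now on.

\smallskip
\textit{Step 2: the twist.} Write $\C^r=V_+\oplus V_0\oplus V_-$, where the summands are the sums of the generalized eigenspaces of $\rho(\gamma)$ with eigenvalues of modulus $>1$, $=1$ and $<1$. The spaces $V_\pm$ are isotropic, orthogonal to $V_0$, and dual to each other. In particular both are non-zero. For $t\in\C^*$, let $h_t$ act on the three summands by $t$, $1$ and $t^{-1}$. It commutes with $\rho(\gamma)$, and it lies in $U(Q)$ when $t$ is real.

Define $\rho_t$ to be $\rho$ on $\pi'$. In the amalgam case let $\rho_t=h_t\rho h_t^{-1}$ on $\pi''$, and in the HNN case let $\rho_t(\beta)=\rho(\beta)h_t$. Then
\[
\rho_t(c_i)=g_i(t)\rho(c_i)g_i(t)^{-1},\qquad g_i(t)=1\ \text{ or }\ g_i(t)=h_t .
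\]
Take a set $U$ from Step 1 containing $x$, and let $L_i$ be the logarithm of $\rho(c_i)$ that it provides. The matrices $g_i(t)L_ig_i(t)^{-1}$ make $(\rho_t)$ a marked family over $\C^*$. For real $t$, composing with $g_i(t)^{-1}\in U(Q)$ near the $i$-th cusp lets us apply Lemma \ref{cusp} to the fixed matrix $T=\rho(c_i)$. Thus its constants do not depend on $t$.

Let $I$ be the set of $t>0$ for which $\rho_t$ has a period map to $D$.

\smallskip
\textit{Step 3: openness.} Let $(t_0,\Phi_0)\in\F(\C^*)$ come from a period map to $D$, with $t_0\in I$. We claim that if $(t,\Phi)\in\F(\C^*)$ is close enough to $(t_0,\Phi_0)$ and $t$ is real, then $t\in I$.

We must show that the map $\HH\to\Fl$ defined by $\Phi$ takes values in $D$. On a disc $\{|z|\leq\delta\}$ around $p_i$, the section $\Phi$ is uniformly close to $\Phi_0$, so it lies in $O_{w_i}$ with bounded coordinates. By Lemma \ref{cusp}$(ii)$, the values lie in $D$ over a smaller punctured disc which does not depend on $(t,\Phi)$. The rest of $X$ is the image of a compact subset of $\HH$, on which the map is uniformly close to a map into the open set $D$. Since $\rho_t(\pi)\subset U(Q)$ preserves $D$, the claim follows.

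Now $x\notin E$, so a local section of $\F(U)\to U$ passes through the point defined by our period map. Near $t=1$, the family $(\rho_t)$ is holomorphically conjugate to the pullback of the family over $U$ by $t\mapsto q(\rho_t)$. So we obtain a section of $\F(\C^*)\to\C^*$ near $t=1$, passing through that point. By the claim, $I$ contains a neighbourhood of $1$.

\smallskip
\textit{Step 4: continuation.} Suppose that $t_j\in I$ converges to $t_0>0$, with $t_j\neq t_0$. We show that $I$ contains a neighbourhood of $t_0$.

Let $f_j$ be a period map for $\rho_{t_j}$. Write $f_j(o)=k_jF_0$, where $k_j\in U(Q)$ and $F_0$ is the standard filtration. For $\eta\in\pi'$ we have $\rho_{t_j}(\eta)=\rho(\eta)$, so $k_j^{-1}\rho(\eta)k_j$ is bounded in $j$ by \eqref{lip}. By Burnside's theorem, $\rho(\pi')$ spans all matrices. Hence $\|k_j\|\,\|k_j^{-1}\|$ is bounded. As $|\det k_j|=1$, the $k_j$ lie in a compact set.

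By \eqref{lip} we may now pass to a subsequence along which $f_j$ converges locally uniformly to a period map $f_0$ for $\rho_{t_0}$. We may also assume that the flags $w_i$ given by Lemma \ref{cusp}$(i)$ do not depend on $j$. The sections $\Phi_j$ then map a fixed disc around $p_i$ into the affine chart $O_{w_i}$. Their coordinates converge on the boundary of a slightly smaller disc, hence on that whole disc by the maximum principle. Therefore $(t_j,\Phi_j)\to(t_0,\Phi_0)$ in $\F(\C^*)$, where $\Phi_0$ is the section defined by $f_0$.

Since $t_j\neq t_0$, the holomorphic function $t$ is non-constant on some local irreducible component of $\F(\C^*)$ at $(t_0,\Phi_0)$. So it maps every neighbourhood of this point onto a neighbourhood of $t_0$ in $\C^*$. By Step 3, $I$ contains all real $t$ near $t_0$.

\smallskip
\textit{Step 5: conclusion.} By Steps 3 and 4, the set of accumulation points of $I$ in $(0,\infty)$ is non-empty, open and closed, and is contained in $I$. So $I=(0,\infty)$. By Lemma \ref{compact}, each Laurent polynomial $\mathrm{tr}\,\rho_t(\eta)$, $\eta\in\pi$, is bounded on $(0,\infty)$, and is therefore constant.

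In the amalgam case, Burnside's theorem for $\pi'$ and $\pi''$ shows that $\mathrm{tr}(ah_tbh_t^{-1})$ is independent of $t$ for all matrices $a,b$. So $h_t$ is scalar. In the HNN case, $\mathrm{tr}(a\rho(\beta)h_t)$ is independent of $t$ for all matrices $a$, so $h_t$ is constant. Both conclusions contradict $V_\pm\neq0$.
\end{proof}

\section{Global bounds on heights}\label{global}

Let $W\subset M$ be a closed subvariety of dimension $d\geq1$, defined and irreducible over $\Q$. A sequence in $W(\Qb)$ is \textbf{generic} if each proper closed $\Q$-subvariety of $W$ contains only finitely many of its terms. There are countably many such subvarieties. Hence, if the special points are Zariski dense in $W$, then $W$ contains a generic sequence of special points.

\subsection{Limits of Galois orbits}

\begin{proposition}\label{nomass}
Let $(x_j)$ be a generic sequence of special points of $W$, and let $\mu$ be a weak limit of the measures $\mu_{x_j}$. Then $\mu$ is a probability measure on $\V\cap W(\C)$, and every negligible subset of $W(\C)$ is $\mu$-null.
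\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{compact}.

Among the trace coordinates choose $t_1,\dots,t_d$ which are algebraically independent on $W$. Let $P\in\Z[t_1,\dots,t_d]$ be non-zero. For large $j$, the number $P(x_j)$ is a non-zero algebraic integer, so $\int\log|P|\,d\mu_{x_j}\geq0$. Since $\log|P|$ is upper semicontinuous,
\begin{equation}\label{pos}
\int\log|P|\,d\mu\geq0 .
\end{equation}

Let $\Delta(s)\subset\C^{d-1}$ be the closed polydisc of radius $s$. A negligible set is covered by countably many sets $Y=\varphi(\Delta(1))$, with $\varphi$ holomorphic near $\Delta(2)$. So it suffices to show that $\mu(Y)=0$ for one such $Y$.

Fix an integer $A\geq1$ and let $k$ be large. Consider the $2^{k^{d+1}}$ polynomials of degree less than $k$ in each $t_i$ with coefficients in $\{0,\dots,2^k-1\}$. These polynomials and their differences are bounded by $e^{ck}$ on the compact set $\V\cup\varphi(\Delta(2))$, where $c$ depends on neither $A$ nor $k$. By Cauchy's estimates, for each of them the Taylor coefficient of $P\circ\varphi$ with multi-index $\nu$ has modulus at most $e^{ck}2^{-|\nu|}$.

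There are $(Ak)^{d-1}$ multi-indices whose entries are all less than $Ak$. Divide the disc of radius $e^{ck}$ into $\exp(O_A(k))$ pieces of diameter at most $2^{-Ak}$. The Taylor coefficients with these multi-indices can be distributed among the pieces in $\exp(O_A(k^d))$ ways. For large $k$ this is less than $2^{k^{d+1}}$, so two of our polynomials have the same distribution. Their difference $P\neq0$ satisfies
\[
\sup_Y|P|\leq(Ak)^{d-1}2^{-Ak}+d\,2^de^{ck}2^{-Ak}\leq e^{(c+1)k}2^{-Ak}
\]
when $k$ is large. Here the second term bounds the contribution of the remaining multi-indices. Now \eqref{pos} gives
\[
0\leq(c+1)k-\mu(Y)\,Ak\log2 .
\]
Since $A$ is arbitrary, $\mu(Y)=0$.
\end{proof}

\subsection{Small heights}

\begin{proposition}\label{small}
Let $(x_j)$ be a generic sequence of special points of $W$.

$(i)$ If $W$ satisfies the assumptions of Proposition \ref{unstable}, then $\hh(x_j)\to0$.

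$(ii)$ If $W=M$, if $\gamma$ is as in Proposition \ref{simple}, and if $\lambda_j$ is an eigenvalue of $\gamma$ at $x_j$, then $h(\lambda_j)\to0$.
\end{proposition}

\begin{proof}
Subsequences of generic sequences are generic, so we may assume that $\mu_{x_j}$ converges to a measure $\mu$.

In case $(i)$, Propositions \ref{unstable} and \ref{nomass} show that $\log^+R=0$ almost everywhere for $\mu$. By Lemma \ref{heights} and the upper semicontinuity in Lemma \ref{compact},
\[
\limsup_j\hh(x_j)=\limsup_j\int\log^+R\,d\mu_{x_j}\leq\int\log^+R\,d\mu=0 .
\]
In case $(ii)$, Propositions \ref{simple} and \ref{nomass} show that the continuous function $\log^+\Lambda_\gamma$ vanishes almost everywhere for $\mu$. We conclude by the inequality in Lemma \ref{heights}.
\end{proof}

\section{Proof of the statements of Section \ref{state}}\label{proofs}

\subsection{Proof of Theorem \ref{mm}}

We make the assumptions allowed by Proposition \ref{tocurve}. Suppose that $Z\not\subset M^{ab}$. Since $Z$ contains the trivial local system, $\dim Z\geq1$.

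The variety $Z$ has a Zariski dense set of algebraic points, so it is defined over $\Qb$. Let $W$ be the union of its Galois conjugates. Then $W$ is irreducible over $\Q$ and its special points are Zariski dense. Each conjugate of $Z$ contains the trivial local system and has unipotent local monodromies. So $W$ satisfies the assumptions of Proposition \ref{unstable}.

Take a generic sequence $(x_j)$ of special points of $W$. By Proposition \ref{small}$(i)$, $\hh(x_j)\to0$. By Lemma \ref{vab}, however, the monodromy of $x_j$ is not virtually solvable for large $j$. This contradicts Theorem \ref{gap}.\qed

\subsection{Proof of Theorem \ref{main}}

We use the following theorem. The height of a point of $\mathbb G_m^N$ is the sum of the heights of its coordinates.

\begin{theorem}[Zhang \cite{Zh}, see also {\cite[Chapter 4]{BG}}]\label{zhang}
Let $V\subset\mathbb G_m^N$ be an irreducible closed subvariety over $\Qb$. Suppose that for every $\varepsilon>0$ the points of height less than $\varepsilon$ are Zariski dense in $V$. Then $V$ is a translate of a subtorus by a torsion point.
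\end{theorem}

Since $X$ is hyperbolic and $(g,n)\neq(0,3)$, it contains an essential one-holed torus or four-holed sphere. For $k\in\Z$, let $\gamma_k$ be the simple closed curve of slope $k$ in this subsurface. The geometric intersection numbers are
\[
i(\gamma_k,\gamma_l)=e\,|k-l|,
\]
with $e=1$ for the torus and $e=2$ for the sphere. In particular no $\gamma_k$ is contractible or peripheral in $X$.

\begin{lemma}\label{indep}
The functions $\phi\mapsto\ell_\phi(\gamma_k)$, $k\in\Z$, are linearly independent on $\mathcal T$.
\end{lemma}

\begin{proof}
Suppose that a finite sum $\sum_ka_k\ell_\phi(\gamma_k)$ vanishes on $\mathcal T$. Fix $\phi$ and $l$. After $m$ Dehn twists of the hyperbolic structure along $\gamma_l$, the length of $\gamma_k$ is
\[
m\,i(\gamma_k,\gamma_l)\,\ell_\phi(\gamma_l)+O(1).
\]
Letting $m\to\infty$, we get $\sum_ka_k|k-l|=0$ for every $l\in\Z$. The second difference of the left side, as a function of $l$, is $2a_l$. So all the $a_l$ vanish.
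\end{proof}

Suppose now that the special points are Zariski dense in $M$, and let $(x_j)$ be a generic sequence of them. Put $N=\dim M+1$. Let $\widetilde M\subset M\times\mathbb G_m^N$ be the variety of tuples $(x,\lambda_1,\dots,\lambda_N)$ in which $\lambda_k$ is an eigenvalue of $\gamma_k$ at $x$. It is finite over $M$.

For $\phi\in\mathcal T$, let $y_\phi\in\widetilde M(\C)$ consist of $q(\rho_\phi)$ and the eigenvalues of largest modulus. By Lemma \ref{sym}, $q(\rho_\phi)$ is a smooth point of $M$ and $\widetilde M\to M$ is \'etale at $y_\phi$. So the $y_\phi$ form a connected set of smooth points of $\widetilde M$. They therefore lie in a single irreducible component $Y$. This component is defined over $\Qb$ and is finite and surjective over $M$.

Lift each $x_j$ to a point $y_j\in Y(\Qb)$. A proper closed subvariety of $Y$ has a proper closed image in $M$, so every tail of the sequence $(y_j)$ is Zariski dense in $Y$. Let $V$ be the closure of the projection of $Y$ to $\mathbb G_m^N$. By Proposition \ref{small}$(ii)$, the heights of the projections of the $y_j$ tend to $0$. By Theorem \ref{zhang}, $V$ is a torsion translate of a subtorus.

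Since $\dim V\leq\dim M<N$, there are integers $a_1,\dots,a_N$, not all zero, such that
\[
\lambda_1^{a_1}\cdots\lambda_N^{a_N}=1\quad\text{on }Y.
\]
Evaluate this relation at $y_\phi$ and take the logarithm of the modulus. As $r\geq2$, Lemma \ref{sym} gives $\sum_ka_k\ell_\phi(\gamma_k)=0$ for all $\phi\in\mathcal T$. This contradicts Lemma \ref{indep}.\qed

\begin{remark}
The same proof gives a statement which is locally uniform in the curve. Let $\mathcal C$ be a compact subset of the Teichm\"uller space of type $(g,n)$. Then the points of $M$ which are special for at least one curve in $\mathcal C$ are not Zariski dense. Indeed, take a generic sequence with $x_j$ special for $X_j\in\mathcal C$, and assume $X_j\to X$. The proof of Lemma \ref{compact} shows that the $\mu_{x_j}$ are supported in a fixed compact set, and that their limits are supported on the set $\V$ attached to $X$. The rest of the argument is unchanged.
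\end{remark}

\subsection{Proof of Corollaries \ref{curves} and \ref{groups}}

An infinite subset of an irreducible curve is Zariski dense. So Corollary \ref{curves} follows from Theorem \ref{mm} and Lemma \ref{geom}.

For Corollary \ref{groups}, a surjection from $\pi$ onto the free group of rank two embeds $G\times G$ in $\Hom(\pi,G)$. Let $Y$ be an irreducible component of $\Hom(\pi,G)$ containing $G\times G$, and let $Z$ be the closure of $q(Y)$. Then $Z$ contains the trivial local system. It also contains a point whose monodromy is Zariski dense in $[G,G]$, and so is not virtually abelian. If the representations of geometric origin were Zariski dense in $\Hom(\pi,G)$, they would be dense in $Y$, and the special points would be dense in $Z$. This contradicts Theorem \ref{mm}.\qed

\end{document}
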